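\documentclass[12pt,a4paper,leqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Li}{\mathscr{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ch}{\mathrm{CH}}
\newcommand{\sm}{{\mathrm{sm}_*\mathrm{Ch}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\mathrm{Hom}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
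\newtheorem{cons}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{que}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Smooth families do not generate algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We show that Chow rings and algebraic cobordism rings of smooth projective varieties need not be generated by pushforwards of Chern classes along smooth projective morphisms. This answers a question of Annala and, for projective families, a question of Kollár and Voisin. For example, if a projective variety in characteristic 0 admits a smooth morphism onto a smooth quadric of dimension five, then all intersection numbers of divisors on it are even. The obstruction is symplectic: using integral virtual cycles, we prove that the tautological numbers of every Hamiltonian fibration over a sphere $S^{2c}$ with $c \geq 3$ are even.
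\end{abstract}

\tableofcontents

\section{Introduction}

The algebraic bordism groups of Levine and Morel \cite{LM} are generated by smooth varieties equipped with line bundles. The direct way of making this construction contravariant in a scheme $X$ is to replace smooth varieties by smooth families over $X$, as in the proper-smooth theory of Yokura \cite{Yo}. Annala \cite{An} built his cobordism rings $\Omega^*(X)$ from the much larger class of quasi-smooth morphisms instead. He asked \cite[Question 3.1]{An} whether the smooth ones would have sufficed, that is, whether the map
$$\eta: \mathbb{OM}^{\mathrm{proper}}_{\mathrm{smooth}}(X \to X) \to \Omega^*(X)$$
sending $[Y \xrightarrow{\pi} X; \Li_1,\dots,\Li_m]$ to $\pi_!(c_1(\Li_1) \cdots c_1(\Li_m))$ is surjective.

The same problem arose in the work of Kollár and Voisin \cite{KV} on smoothing algebraic cycles. They proved that in characteristic 0 every cycle class on a smooth projective variety $X$ is a pushforward of intersections of divisors along a \emph{flat} morphism with smooth projective source. They left open \cite[Question 1.11]{KV} whether the subgroup $\ch^*(X)_\sm \subset \ch^*(X)$ obtained from \emph{smooth} morphisms can be proper. A counterexample has to rule out all smooth families over $X$ at once, with no bound on the dimension of the fibres and no control of their moduli.

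\subsection{Summary of results}

We construct an obstruction that applies to all smooth projective families. Its simplest consequence is the following (Theorem \ref{Quadric} and Corollary \ref{NotSurjective}).

\begin{thm*}
Let $Q$ be a smooth quadric of dimension $5$ or $6$ over a field of characteristic $0$, and let $Y \to Q$ be a smooth projective morphism. Then every zero-cycle on $Y$ that is an integral polynomial in Chern classes of vector bundles has even degree. In particular, if $Q$ has a rational point, then $\ch^*(Q)_\sm \neq \ch^*(Q)$, and $\eta$ is not surjective for $X = Q$.
\end{thm*}

The failure is widespread. It occurs in codimension $c$ and dimension $n$ whenever $3 \leq c \leq n$ and $n \geq 5$. In Section \ref{Further} we show that it occurs on a complex quadric exactly when the dimension is at least $5$, and on the complete flag variety of a complex simple group exactly when the group is not of type $A$ or $C$. It also occurs in every birational class of complex varieties of dimension at least $7$.

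These results come from a statement in symplectic topology. By a \emph{Hamiltonian fibration} we mean a bundle of closed manifolds whose total space carries a closed $2$-form that is nondegenerate on the fibres. In Corollary \ref{Spheres} we prove:

\begin{thm*}
Let $Y \to S^{2c}$ be a Hamiltonian fibration with $c \geq 3$ and $\dim_\R Y = 2m$. Then $t_1 \cdots t_m = 0$ for all $t_1,\dots,t_m \in H^2(Y; \Z/2)$.
\end{thm*}

The underlying property is descent along bundles of $2$-spheres. Call a mod $2$ cohomology class on $X$ \emph{tautological} if it is a sum of fibre integrals of products of degree two classes along Hamiltonian fibrations over $X$. Suppose two maps from a closed symplectic manifold $B$ to $X$ become homotopic on an oriented $S^2$-bundle over $B$. Theorem \ref{Descent} says that they agree on tautological classes. The homotopy is a family of spheres in $X$, and the holomorphic sections of a fibration over these spheres form a virtual cobordism between its two pullbacks to $B$. Arbitrary cohomology classes do not satisfy this descent, and the generator of $H^6(S^6;\Z/2)$ is already a counterexample (Proposition \ref{Test}).

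\subsection{Related work}

Parity statements of this kind are classical when the family has a linear structure group. Bott \cite{Bo} showed that the $c$-th Chern class of a complex vector bundle on $S^{2c}$ is divisible by $(c-1)!$, and degrees of products of divisors on a complete flag variety are governed by the torsion index of Grothendieck \cite{Gr}. Kollár and Voisin used the torsion index to give cycles outside the subring generated by Chern classes, and they named homogeneous varieties as possible counterexamples to their question. In the positive direction, they proved $\ch^*(X)_\sm = \ch^*(X)$ for abelian varieties. Huang \cite{Hu} has extended their smoothing theorem to algebraic cobordism.

Tautological classes of Hamiltonian fibrations have been studied with real coefficients by Reznikov \cite{Re}, Januszkiewicz and Kędra \cite{JK}, and Kędra and McDuff \cite{KM}. Holomorphic sections were used to constrain Hamiltonian fibrations by Seidel \cite{Se} and by Lalonde, McDuff and Polterovich \cite{LMP}, and sections over families of spheres appear in the work of Savelyev \cite{Sa}. Construction \ref{Classes} below is a topological version of the quasimap line bundles of Givental \cite{Gi}.

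Rational Gromov--Witten theory cannot see our obstruction, which is $2$-torsion. We rely on the global Kuranishi charts of Abouzaid, McLean and Smith \cite{AMS} and of Hirschi and Swaminathan \cite{HS}, and on the integral cycles constructed by Bai and Xu \cite{BX} following a proposal of Fukaya and Ono \cite{FO}. The closest earlier applications of these tools are the cohomological splitting theorems for smooth projective families in \cite{AMS} and \cite{BPX}.

\subsection{On the assumptions}\label{Assumptions}

The proof needs a Kähler form on the total space of the family. We therefore work in characteristic $0$ and with projective morphisms. For the question of \cite{An} this loses nothing, since all schemes there are quasi-projective. The definition of $\ch^*(X)_\sm$ in \cite{KV} is worded with proper morphisms, although the arguments there take them to be projective. We use the projective version throughout, and we make no claim about proper families whose total space is not Kähler. We do not address the second half of \cite[Question 3.1]{An}, which concerns the kernel of $\eta$.

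\section{Background}

This section fixes notation and states the results we quote. Unless other coefficients are displayed, $H^*$ denotes sheaf cohomology with coefficients in $\F = \Z/2$, and integrals take values in $\F$.

\subsection{Smooth pushforwards of Chern classes}

Let $X$ be a smooth projective variety over a field of characteristic $0$.

\begin{defn}[Cf. {\cite[Definition 1.4]{KV}}]
The subgroup $\ch^*(X)_\sm \subset \ch^*(X)$ is generated by the classes $\pi_* z$, where $\pi: Y \to X$ is smooth and projective, and $z$ is an integral polynomial in Chern classes of vector bundles on $Y$.
\end{defn}

Any such $z$ is the pushforward of a polynomial in divisor classes along a smooth projective morphism $Y' \to Y$, by \cite[Lemma 2.5]{KV}. Hence it is enough to let $z$ run through products of divisors. Taking fibre products and compositions shows that $\ch^*(X)_\sm$ is a subring, and that it is stable under arbitrary pullbacks and under smooth projective pushforwards. It contains $(c-1)!\,\ch^c(X)$ for $c \geq 1$, and thus all classes of codimension at most $2$ (see \cite[Sections 2 and 3.1]{KV}).

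\begin{lem}\label{Cokernel}
The image of $\eta$ is a submodule over the Lazard ring $\Laz$, and
$$\Z \otimes_\Laz \operatorname{coker}(\eta) \cong \ch^*(X) / \ch^*(X)_\sm.$$
\end{lem}
\begin{proof}
As $X$ is smooth, $\Omega^*(X)$ is the ring of Levine and Morel \cite{An}. By \cite{LM}, the ring $\Laz = \Omega^*(pt)$ is spanned by smooth projective varieties, which gives the first claim. Again by \cite{LM}, there is an isomorphism $\Z \otimes_\Laz \Omega^*(X) \cong \ch^*(X)$ compatible with pushforwards and first Chern classes. The image of $\eta$ therefore maps onto $\ch^*(X)_\sm$.
\end{proof}

\subsection{Hamiltonian fibrations and tautological classes}

\begin{defn}
A \emph{Hamiltonian fibration} over a smooth manifold $X$ is a proper submersion $\pi: Y \to X$ of constant relative dimension, such that some closed $2$-form $\omega_Y$ on $Y$ is nondegenerate on every fibre. A class in $H^*(X)$ is \emph{tautological} if it is a sum of fibre integrals
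$$\pi_!(t_1 \cdots t_m),$$
where $\pi: Y \to X$ is a Hamiltonian fibration and $t_1,\dots,t_m \in H^2(Y)$.
\end{defn}

Hamiltonian fibrations pull back along smooth maps. Since every continuous map of manifolds is homotopic to a smooth one, tautological classes are stable under all pullbacks.

\begin{ex}\label{AlgebraicExample}
A smooth morphism of smooth complex projective varieties is a Hamiltonian fibration, with $\omega_Y$ a Kähler form. Hence the mod $2$ cycle class of every element of $\ch^*(X)_\sm$ is tautological.
\end{ex}

\subsection{Stable maps and derived orbifolds}\label{StableMaps}

Let $(P, \omega_P)$ be a closed symplectic manifold with a compatible almost complex structure $J$. Fix a set $\mathcal{A} \subset H_2(P;\Z)$ on which $\omega_P$ takes a single positive value and $c_1(TP)$ takes a single value $c_1(\mathcal{A})$. Denote by $M$ the space of $J$-holomorphic stable maps $u: \Sigma_u \to P$ of genus zero, without marked points, whose class lies in $\mathcal{A}$. Its expected dimension is
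$$d = \dim_\R P + 2 c_1(\mathcal{A}) - 6.$$

We use the following properties of the Gromov topology (see \cite[Chapter 5]{MS}).
\begin{enumerate}
\item[($G_1$)] The space $M$ is compact and metrizable, and only finitely many classes of $\mathcal{A}$ occur in it.
\item[($G_2$)] The image of $u$ depends continuously on $u \in M$ in the Hausdorff distance. If $O \subset P$ is an open neighbourhood of this image, then all stable maps near $u$ land in $O$ and have the same class as $u$ in $H_2(O;\Z)$.
\end{enumerate}
We call $u \in M$ a \emph{regular sphere} if it is an embedding of a smooth sphere and the linearized Cauchy--Riemann operator $D_u$ is surjective. Near such a point, $M$ is a manifold of dimension $d$.

Following \cite[Definition 1.4]{BX}, a \emph{derived orbifold} $(\U, \E, s)$ consists of a smooth effective orbifold $\U$, an orbifold vector bundle $\E$ and a continuous section $s$ of $\E$. Its virtual dimension is $\dim \U - \operatorname{rank} \E$. It is \emph{compact} if $s^{-1}(0)$ is compact, and \emph{oriented} if $T\U - \E$ is oriented. It is \emph{normally complex} if the nontrivial parts of the isotropy representations on $T\U$ and $\E$ carry compatible complex structures. We write $\U_{\mathrm{free}}$ for the open locus with trivial isotropy.

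\begin{thm}[{\cite[Proposition 6.1]{AMS}, \cite[Theorem 1.1]{HS}, \cite[Section 6]{BX}}]\label{Chart}
There is a compact, oriented, normally complex derived orbifold $(\U,\E,s)$ of virtual dimension $d$, together with a homeomorphism $s^{-1}(0) \cong M$ that identifies isotropy groups with automorphism groups of stable maps. Near a regular sphere, $s$ is topologically transverse: in suitable continuous coordinates and a continuous trivialization of $\E$, it is the projection $\R^d \times \R^r \to \R^r$.
\end{thm}

The last assertion can be read off from the construction (see \cite[Section 2.1]{HS}). The orbifold is the quotient by a compact group of a space of solutions $(u, F, \nu)$ of a perturbed equation $\bar\partial_J u + \langle \nu \rangle = 0$. Here $F$ is a basis of sections of an ample line bundle on the domain, and $\nu$ lies in a finite dimensional vector space. The section $s$ records $\nu$ and the failure of $F$ to be unitary. At a regular sphere, the implicit function theorem allows us to vary $F$ and $\nu$ freely, so $s$ is a submersion there. The remaining steps, namely stabilizing by a vector bundle and choosing a smooth structure, preserve topological transversality.

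\begin{thm}[{\cite[Theorem 1.1 and Section 1.1.2]{BX}}]\label{FOP}
Let $(\U,\E,s)$ be a compact, oriented, normally complex derived orbifold of virtual dimension $d$, and let $\K$ be a compact neighbourhood of $s^{-1}(0)$. Then $s$ can be approximated uniformly on $\K$ by smooth sections $s'$ with the following properties. The section $s'$ is transverse to zero on $\U_{\mathrm{free}}$, and the closure $\overline Z$ of the $d$-manifold
$$Z = s'^{-1}(0) \cap \K \cap \U_{\mathrm{free}}$$
is a compact stratified pseudomanifold with $\dim (\overline Z \setminus Z) \leq d-2$. In particular, $\overline Z$ has a fundamental class extending that of $Z$.
\end{thm}

These two theorems enter the paper only through the next proposition. We need neither the invariance of the virtual cycle nor any of the Gromov--Witten axioms.

\begin{prop}\label{Stokes}
Let $M^\circ \subset M$ be an open subset consisting of regular spheres. If $\alpha \in H^d_c(M^\circ)$ maps to zero in $H^d(M)$, then $\int_{M^\circ} \alpha = 0$.
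\end{prop}
\begin{proof}
The group $H^d_c(M^\circ)$ is spanned by classes of points. Write $\alpha = [x_1] + \cdots + [x_n]$ with the $x_i$ distinct. We have to show that $n$ is even.

Let $D^d$ be the open unit ball, and let $\overline D{}^r_\epsilon$ be the closed ball of radius $\epsilon$. By Theorem \ref{Chart}, the points $x_i$ have disjoint closed neighbourhoods $\overline O_i \cong \overline D{}^d_1 \times \overline D{}^r_1$ in $\U_{\mathrm{free}}$, with interiors $O_i \cong D^d \times D^r$, over which $\E$ is trivial and $s$ is the second projection. Choose a continuous metric on $\E$ that is standard in these trivializations, and a compact neighbourhood $\K$ of $M \cup \bigcup_i \overline O_i$. For $0 \leq \epsilon < 1$ put
$$M_\epsilon = \{x \in \K : |s(x)| \leq \epsilon\}.$$

The set $M_\epsilon \cap O_i = D^d \times \overline D{}^r_\epsilon$ is open in $M_\epsilon$ and proper over $D^d$. Let $a_i \in H^d_c(M_\epsilon \cap O_i)$ be the pullback of the generator of $H^d_c(D^d)$, and let $\alpha_\epsilon \in H^d(M_\epsilon)$ be the sum of the extensions by zero of the $a_i$. These classes are compatible with restriction, and $\alpha_0 = 0$ by assumption. Sheaf cohomology of compact spaces takes decreasing intersections to colimits. We can therefore fix $\epsilon > 0$ such that $\alpha_\epsilon = 0$ and $M_\epsilon$ lies in the interior of $\K$.

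Now take $s'$ as in Theorem \ref{FOP} with $|s' - s| < \epsilon$ on $\K$. Then $\overline Z \subset M_\epsilon$, and
$$0 = \langle \alpha_\epsilon, [\overline Z] \rangle = \sum_{i=1}^n \int_{Z \cap O_i} a_i.$$
All zeros in $O_i$ of the linear homotopy from $s$ to $s'$ lie in the closed subset $D^d \times \overline D{}^r_\epsilon$. The two sections thus have the same Euler class with support in this subset. By Poincaré duality on the topological manifold $O_i$, their zero sets $D^d \times 0$ and $Z \cap O_i$ have the same class in the Borel--Moore homology of $D^d \times \overline D{}^r_\epsilon$. Each of the $n$ integrals is therefore $1$, and $n$ is even.
\end{proof}

\section{Descent along sphere bundles}

In this section we construct the obstruction. For an oriented Euclidean vector bundle $V$ of rank $3$, we write $S(V)$ for its bundle of unit spheres. Our goal is the following.

\begin{thm}[Descent]\label{Descent}
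Let $B$ be a closed symplectic manifold, let $V$ be an oriented Euclidean vector bundle of rank $3$ on $B$, and let $X$ be a manifold. Suppose that $g_0, g_1: B \to X$ become homotopic after composition with $S(V) \to B$. Then
$$g_0^* \kappa = g_1^* \kappa \in H^*(B)$$
for every tautological class $\kappa \in H^*(X)$.
\end{thm}

\subsection{Failure of descent for arbitrary classes}

We first check that the conclusion of the theorem is a real restriction on $\kappa$. Call a closed manifold \emph{diagonally flat} if it has the form $\R^n / \Gamma$, where $\Gamma$ is a discrete group of isometries that acts freely and has diagonal linear parts. Products of circles and Klein bottles are examples.

\begin{lem}\label{Flat}
Every diagonally flat manifold is a retract of a closed symplectic manifold.
\end{lem}
\begin{proof}
Let $\Gamma$ act on $\R^n / \Z^n$ through its linear parts, whose diagonal entries are $\pm 1$. The form $\sum_i dx_i \wedge dy_i$ descends to the closed manifold $(\R^n \times \R^n/\Z^n)/\Gamma$. The projection from this manifold to $\R^n/\Gamma$ has the section $y = 0$.
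\end{proof}

\begin{prop}\label{Test}
Let $\iota$ be the generator of $H^6(S^6)$. There are a closed symplectic manifold $B$, an oriented Euclidean vector bundle $V$ of rank $3$ on $B$, and a map $g: B \to S^6$, such that $g^* \iota \neq 0$ and the composition $S(V) \to B \to S^6$ is null-homotopic.
\end{prop}
\begin{proof}
Let $N$ be the product of a Klein bottle and a circle. Choose $x \in H^1(N)$ pulled back from the Klein bottle with $x^2 \neq 0$, and let $y$ be the pullback of the generator of $H^1(S^1)$. Let $L_1$ and $L_2$ be the flat real line bundles with holonomy $\pm 1$ classified by $x$ and $y$, and put
$$V = L_1 \oplus L_2 \oplus (L_1 \otimes L_2).$$
Then $V$ is oriented, and
$$w_3(V) = xy(x+y) = x^2 y \neq 0.$$
The bundle $V \oplus V$ is trivial. Indeed, it underlies the complex bundle $V \otimes \C$, which has trivial determinant, and every $SU(3)$-bundle on a $3$-manifold is trivial because $SU(3)$ is $2$-connected.

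Dividing the fibres of $V$ by their standard lattices gives a torus bundle $R \to N$. Its total space is a diagonally flat $6$-manifold, and it contains $N$ as the zero section with normal bundle $V$. We write $V$ also for the pullback of $V$ to $R$.

Consider the bundle of $3$-spheres $W = S(V \oplus \R) \to R$, with its two polar sections $R_+$ and $R_-$. The submanifold $N \subset R_+ \subset W$ has trivial normal bundle $V \oplus V$. The Pontryagin--Thom collapse therefore gives a map $G: W \to S^6$ that is constant on $R_-$, and such that $G^*\iota$ is Poincaré dual to $N$. Let $g: R \to S^6$ be the restriction of $G$ to $R_+$. Since $W$ is the fibrewise suspension of $S(V)$, the map $G$ is a null-homotopy of $S(V) \to R \to S^6$. On the other hand, $\int_R g^*\iota$ is the mod $2$ intersection number of $N$ and $R_+$ in $W$. The normal bundle of $R_+$ is $V$, so
$$\int_R g^* \iota = \int_N w_3(V) = 1.$$
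Finally, pull back $V$ and $g$ along a retraction $B \to R$ given by Lemma \ref{Flat}.
\end{proof}

\subsection{Construction of the moduli space}

We now begin the proof of Theorem \ref{Descent}. We may assume that $B$ is connected, that the maps and the homotopy are smooth, and that
$$\kappa = \pi_!(t_1 \cdots t_m)$$
for a single Hamiltonian fibration $\pi: Y \to X$. Put $C = S(V)$, and let $Y_i \to B$ be the pullback of $Y$ along $g_i$.

Let $\T$ be the $2$-torus. Choose disjoint open discs $U_0, U_1 \subset \T$ and a smooth function $\T \to [0,1]$ that equals $i$ on $U_i$. Composing with the homotopy gives a map $C \times \T \to X$, and we set
$$P = (C \times \T) \times_X Y, \qquad B' = B \times \T.$$
The closed manifold $P$ comes with a map $e: P \to Y$ and a submersion $f: P \to B'$. For $b \in B'$, denote by $C_b$ and $P_b$ the fibres of $C \times \T$ and $P$ over $b$. By construction,
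\begin{equation}\label{Product}
f^{-1}(B \times U_i) = (Y_i \times_B C) \times U_i.
\end{equation}

\begin{cons}[The symplectic form and the almost complex structure]\label{Structures}
Give $B'$ a product symplectic form $\omega'$. A metric connection on $V$ induces a connection on the vertical tangent bundle of $C$. Its curvature is a closed $2$-form $\sigma$ on $C$ that restricts to the round area form on each fibre. We use the symbols $\omega_Y$, $\sigma$ and $\omega'$ also for the pullbacks of these forms to $P$.

Let $\mathcal{F} \subset \mathcal{V} \subset TP$ be the vertical tangent bundles of $P \to C \times \T$ and of $f$. Let $\mathcal{G} \subset \mathcal{V}$ be the $\omega_Y$-orthogonal complement of $\mathcal{F}$. It projects isomorphically onto the tangent planes of the spheres $C_b$. Fix $\lambda$ so large that $\omega_Y + \lambda \sigma$ is positive on $\mathcal{G}$. This form is then nondegenerate on $\mathcal{V}$, and we let $\mathcal{H} \cong f^* TB'$ be the orthogonal complement of $\mathcal{V}$ with respect to it. For every $\mu$, the decomposition
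$$TP = \mathcal{F} \oplus \mathcal{G} \oplus \mathcal{H}$$
is orthogonal for the closed form
$$\omega_P = \omega_Y + \lambda \sigma + \mu \omega'.$$

As $\mu \to \infty$, the restriction of $\mu^{-1}\omega_P$ to $\mathcal{H}$ converges uniformly to $\omega'$. The compatible complex structure that polar decomposition assigns to a nondegenerate form and a fixed metric depends continuously on the form. We can thus fix $\mu$ so large that $\omega_P$ is symplectic and $\mathcal{H}$ has a complex structure $J_\mathcal{H}$ that is compatible with $\omega_P$ and tamed by $\omega'$.

Choose an $\omega_Y$-compatible complex structure on the vertical tangent bundle of $\pi$, and pull it back to a structure $J_\mathcal{F}$ on $\mathcal{F}$. Let $j$ be the standard complex structure of the spheres $C_b$, lifted to $\mathcal{G}$. Then
$$J = J_\mathcal{F} \oplus j \oplus J_\mathcal{H}$$
is compatible with $\omega_P$. For $b \in B \times U_i$, the identification (\ref{Product}) exhibits $P_b$ as a product $F \times C_b$ of almost complex manifolds, where $F$ is a fibre of $\pi$.
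\end{cons}

Let $\mathcal{A} \subset H_2(P;\Z)$ be the set of classes that map to zero in $H_2(Y;\Z)$ and to $[C_b]$ in $H_2(C \times \T;\Z)$. The form $\omega_P$ takes the value $\lambda \int_{C_b} \sigma$ on all of them. The complex bundle $\mathcal{F}$ is pulled back from $Y$, and $\mathcal{H}$ is isomorphic to a complex bundle pulled back from $B'$. Hence $c_1(\mathcal{A}) = 2$. We let $M$ be the resulting space of stable maps, as in Section \ref{StableMaps}. Its expected dimension is
$$d = \dim_\R P - 2 = \dim_\R Y_i + 2.$$

\begin{lem}\label{Vertical}
Every $u \in M$ maps into a single fibre $P_b$.
\end{lem}
\begin{proof}
For $v \in TP$ we have $\omega'(v, Jv) \geq 0$, with equality only when $v \in \mathcal{V}$. Since $\omega'$ vanishes on $\mathcal{A}$, the differential of $u$ takes values in $\mathcal{V}$. The domain of $u$ is connected, so $f \circ u$ is constant.
\end{proof}

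We obtain a continuous map $(\beta, \tau): M \to B \times \T$. Put $M^\circ = \tau^{-1}(U_0 \sqcup U_1)$.

\begin{lem}\label{Ends}
The stable maps in $\tau^{-1}(U_i)$ are the spheres $\{y\} \times C_b$ in (\ref{Product}), and they are regular. Consequently
$$M^\circ \cong (Y_0 \times U_0) \sqcup (Y_1 \times U_1).$$
\end{lem}
\begin{proof}
Suppose $u \in M$ lands in $P_b = F \times C_b$ with $b \in B \times U_i$. Its projection to $F$ is holomorphic and has area $\int u^* \omega_Y = 0$, so it is constant. Its projection to $C_b$ is then a stable map of genus zero and degree one without marked points, which is an isomorphism. Conversely, each sphere $\{y\} \times C_b$ has its class in $\mathcal{A}$. The resulting continuous bijection $Y_i \times U_i \to \tau^{-1}(U_i)$ is proper, and hence a homeomorphism.

It remains to show that $D_u$ is surjective for $u: C_b \to \{y\} \times C_b$. As $P_b$ is an almost complex submanifold, $D_u$ preserves the subbundle $u^*\mathcal{V}$. There it is the Dolbeault operator on the sum of the trivial bundle with fibre $T_y F$ and the bundle $TC_b \cong \mathcal{O}(2)$. This operator is surjective.

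The quotient $u^*(TP/\mathcal{V})$ is the trivial real bundle with fibre $T_b B'$. It carries the complex structures $J_z = J_\mathcal{H}(u(z))$, $z \in C_b$, which are all tamed by the constant form $\omega'_b$. For any map $v: C_b \to P$ we have
$$df \circ \bar\partial_J v = \tfrac12 \bigl( d(f \circ v) + J_\mathcal{H}(v) \circ d(f \circ v) \circ j \bigr).$$
Linearizing at $u$, where $d(f \circ u) = 0$, we find that the operator induced by $D_u$ on the quotient is
$$\overline D \xi = \tfrac12 (d\xi + J_z \circ d\xi \circ j), \qquad \xi: C_b \to T_b B'.$$
If $\overline D \xi = 0$, then the exact form $\xi^* \omega'_b$ is nonnegative, and it is positive wherever $d\xi \neq 0$. Hence $\xi$ is constant, and the kernel of $\overline D$ has dimension $\dim_\R B'$. The space of complex structures tamed by $\omega'_b$ is contractible, so the quotient bundle has degree zero. By Riemann--Roch, the real index of $\overline D$ is also $\dim_\R B'$. Thus $\overline D$ is surjective, and so is $D_u$.
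\end{proof}

\subsection{Degree two classes on the moduli space}

The space $M$ will serve as a cobordism between $Y_0$ and $Y_1$, and we need to extend the classes $t_1,\dots,t_m$ over it. There is no evaluation map $M \to Y$, because $C \to B$ need not have a section. We use instead that these classes have degree zero on every curve in $M$.

\begin{cons}[The classes $\widetilde t$\,]\label{Classes}
Let $q: C_M \to M$ be the pullback of $C \to B$ along $\beta$, and let
$$I = \{(u,x) \in M \times P : x \in u(\Sigma_u)\}.$$
The space $I$ is compact by $(G_1)$ and $(G_2)$. By Lemma \ref{Vertical}, the projection $p: I \to M$ factors as
$$I \xrightarrow{\phi} C_M \xrightarrow{q} M,$$
where $\phi$ is induced by $P \to C$. We write $e$ also for the composition $I \to P \to Y$.

The fibre $I_u = u(\Sigma_u)$ is a finite union of smooth images of spheres. Its Hausdorff dimension, and hence its covering dimension, is at most $2$. By proper base change, $R^k p_* \F = 0$ for $k > 2$, and the stalk of $R^2 p_* \F$ at $u$ is $H^2(I_u)$. Consider the functionals
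$$H^2(I_u) \to \F, \qquad a \mapsto \langle u^* a, [\Sigma_u] \rangle.$$
Every $a \in H^2(I_u)$ extends to an open neighbourhood of $I_u$ in $P$, and by $(G_2)$ such an extension has the same value on all nearby stable maps. The functionals therefore define a map of sheaves $R^2 p_* \F \to \F$. This gives a morphism
$$\mathrm{tr}: Rp_* \F \to \F[-2].$$

Since $q$ is a bundle of $2$-spheres, Verdier duality \cite[Chapter III]{KS} gives
$$\Hom(Rq_* R\phi_* \F, \F[-2]) \cong \Hom(R\phi_* \F, \F).$$
The morphism corresponding to $\mathrm{tr}$ induces a map $\phi_!: H^2(I) \to H^2(C_M)$ with $q_! \circ \phi_! = \mathrm{tr}$.

Let $t \in H^2(Y)$. The classes of $\mathcal{A}$ map to zero in $H_2(Y;\Z)$, so $q_! \phi_! e^* t = \mathrm{tr}(e^* t) = 0$. By the Gysin sequence
$$0 \to H^2(M) \xrightarrow{q^*} H^2(C_M) \xrightarrow{q_!} H^0(M),$$
there is a unique class $\widetilde t \in H^2(M)$ with $q^* \widetilde t = \phi_! e^* t$.
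\end{cons}

\begin{lem}\label{Restriction}
The restriction of $\widetilde t$ to $Y_i \times U_i$ is the pullback of $t$ along $Y_i \times U_i \to Y_i \to Y$.
\end{lem}
\begin{proof}
Over the open set $Y_i \times U_i$, the map $\phi$ is a homeomorphism by Lemma \ref{Ends}, and it identifies $\mathrm{tr}$ with integration along the fibres of $q$. Hence $\phi_!$ restricts to the inverse of $\phi^*$ there. Under this identification, $e$ is the composition of $q$ with $Y_i \times U_i \to Y$. The two classes in the statement thus have the same pullback along $q$. The Gysin sequence over $Y_i \times U_i$ shows that $q^*$ is injective in degree $2$.
\end{proof}

\subsection{The parity theorem}

\begin{proof}[Proof of Theorem \ref{Descent}]
Let $\gamma \in H^*(B)$ be a class of degree $\dim_\R Y_i - 2m$, and put
$$\xi = \beta^* \gamma \cdot \widetilde t_1 \cdots \widetilde t_m \in H^{d-2}(M).$$
Let $\theta_i$ be the generator of $H^2_c(U_i)$. The sum $\theta_0 + \theta_1$ maps to zero in $H^2(\T)$, so the class
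$$\alpha = \xi|_{M^\circ} \cdot \tau^*(\theta_0 + \theta_1) \in H^d_c(M^\circ)$$
maps to zero in $H^d(M)$. By Lemma \ref{Ends} we may apply Proposition \ref{Stokes}. Using Lemma \ref{Restriction}, and omitting pullbacks to $Y_i$ from the notation, we obtain
\begin{align*}
0 = \int_{M^\circ} \alpha &= \int_{Y_0} \gamma \cdot t_1 \cdots t_m + \int_{Y_1} \gamma \cdot t_1 \cdots t_m \\
&= \int_B \gamma \cdot (g_0^* \kappa + g_1^* \kappa).
\end{align*}
As $\gamma$ is arbitrary, Poincaré duality on $B$ gives $g_0^*\kappa = g_1^*\kappa$.
\end{proof}

Combining descent with Proposition \ref{Test} gives the obstruction in the form we will use.

\begin{thm}\label{Parity}
Let $K$ be a closed symplectic manifold or a diagonally flat manifold. Then every tautological class on $S^6 \times K$ is pulled back from $K$.
\end{thm}
\begin{proof}
Write the class as $\kappa = 1 \times \kappa_0 + \iota \times \kappa_1$ with $\kappa_0, \kappa_1 \in H^*(K)$. We must show that $\kappa_1 = 0$. By Lemma \ref{Flat} we may assume that $K$ is symplectic. Take $B$, $V$ and $g$ from Proposition \ref{Test}. The maps $g \times \mathrm{id}$ and $\mathrm{const} \times \mathrm{id}$ from $B \times K$ to $S^6 \times K$ become homotopic on $S(V) \times K$. Theorem \ref{Descent} gives $g^* \iota \times \kappa_1 = 0$. Since $g^*\iota \neq 0$, the Künneth formula shows that $\kappa_1 = 0$.
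\end{proof}

\begin{cor}\label{Spheres}
For $c \geq 3$, every tautological class in $H^{2c}(S^{2c})$ is zero. Equivalently, all top degree products of degree two classes vanish mod $2$ on the total space of a Hamiltonian fibration over $S^{2c}$.
\end{cor}
\begin{proof}
Pull back along a map $S^6 \times (S^1)^{2c-6} \to S^{2c}$ of degree one, and apply Theorem \ref{Parity}.
\end{proof}

\begin{rem}
The bound on $c$ is sharp. The identity of $S^2$ and the twistor fibration $\Proj^3(\C) \to S^4$ are Hamiltonian fibrations, and on both total spaces the top power of the hyperplane class has degree $1$.
\end{rem}

\section{Consequences for Chow rings and cobordism}

\subsection{Quadrics of dimension five and six}

Denote by $Q^n$ the split smooth quadric of dimension $n$. The link between Corollary \ref{Spheres} and algebraic geometry is the classical twistor fibration over $S^6$, which we recall with proof.

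\begin{lem}\label{Twistor}
For $n = 5$ and $n = 6$ there is a $C^\infty$ submersion $Q^n(\C) \to S^6$ whose fibres are complex linear subspaces.
\end{lem}
\begin{proof}
Let $\Oct \cong \R^8$ be the octonions, and let $S^6$ be the sphere of imaginary octonions of norm one. Realize $Q^6(\C)$ as the space of isotropic lines in $\Oct \otimes_\R \C$. For $w \in S^6$, left multiplication by $w$ is an orthogonal complex structure on $\Oct$. Its $(-i)$-eigenspace
$$E_w = \{a + i\, wa : a \in \Oct\}$$
is an isotropic subspace of complex dimension $4$. These subspaces form a smooth vector bundle $E$ on $S^6$.

A nonzero vector $a + ib$ is isotropic exactly when $|a| = |b|$ and $a \perp b$. In that case it lies in $E_w$ for exactly one $w \in S^6$, namely $w = ba^{-1}$. The natural map $\Proj(E) \to Q^6(\C)$ is therefore a diffeomorphism, which settles the case $n = 6$.

The quadric $Q^5(\C)$ is cut out of $Q^6(\C)$ by the hyperplane $1^\perp$. This hyperplane contains no $E_w$, because $1 + iw \in E_w$. Hence $E \cap 1^\perp$ is a subbundle of rank $3$, and $Q^5(\C) = \Proj(E \cap 1^\perp)$.
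\end{proof}

\begin{thm}\label{Quadric}
Let $Q$ be a smooth quadric of dimension $5$ or $6$ over a field of characteristic $0$, and let $Y \to Q$ be a smooth projective morphism. Then every zero-cycle on $Y$ that is an integral polynomial in Chern classes of vector bundles has even degree.
\end{thm}
\begin{proof}
By \cite[Lemma 2.5]{KV}, it is enough to treat products of divisors. The data are defined over a finitely generated subfield, and degrees do not change under field extensions. We may therefore assume that the ground field is $\C$ and that $Y$ is connected.

By Lemma \ref{Twistor}, the composition $Y(\C) \to Q(\C) \to S^6$ is a proper submersion whose fibres are complex submanifolds of $Y(\C)$. A Kähler form on $Y(\C)$ is nondegenerate on them, so the composition is a Hamiltonian fibration. The claim now follows from Corollary \ref{Spheres}.
\end{proof}

Let $h$ be the hyperplane class of $Q^5$, and let $\ell_i$ be the class of a linear subspace of dimension $i$. Recall that $\ch^*(Q^5)$ has the basis $1, h, h^2, \ell_2, \ell_1, \ell_0$, and that $h^{5-i} = 2\ell_i$ and $h^i \ell_i = \ell_0$ for $i = 0,1,2$.

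\begin{cor}\label{NotSurjective}
The following hold over any field of characteristic $0$.
\begin{enumerate}[i.]
\item The ring $\ch^*(Q^5)_\sm$ is generated by $h$, and
$$\ch^*(Q^5) / \ch^*(Q^5)_\sm \cong (\Z/2)^3.$$
\item If $Q$ is a smooth quadric of dimension $5$ or $6$, then the cobordism class of a rational point of $Q$ is not in the image of $\eta$.
\item Let $n \geq 5$ and $X = Q^5 \times \Proj^{n-5}$. Then $\ch^c(X)_\sm \neq \ch^c(X)$ for all $3 \leq c \leq n$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{Quadric}, all zero-cycles in $\ch^*(Q)_\sm$ have even degree. This gives $ii.$, because the image of $\eta$ maps into $\ch^*(Q)_\sm$. It also shows that $\ell_i \notin \ch^*(Q^5)_\sm$, since $h^i \ell_i = \ell_0$, and this proves $i.$

For $iii.$, the classes $\ell_i \times [\Proj^k]$ with $0 \leq i \leq 2$ and $0 \leq k \leq n-5$ occur in all codimensions from $3$ to $n$. Multiplying one of them by hyperplane classes and pushing forward to $Q^5$ gives $\ell_0$. Hence none of them lies in $\ch^*(X)_\sm$.
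\end{proof}

\subsection{Further examples}\label{Further}

In this subsection the ground field is $\C$. By Lemma \ref{Cokernel}, each failure of $\ch^*(X)_\sm = \ch^*(X)$ below is also a failure of the surjectivity of $\eta$. We start with a Noether--Lefschetz theorem for smooth pushforwards. It holds for every smooth hyperplane section, with no genericity assumption.

\begin{prop}\label{Lefschetz}
Let $X$ be a smooth hyperplane section of a smooth projective variety $W$, with $\dim X = 2c \geq 6$. Then the mod $2$ cycle class of every element of $\ch^c(X)_\sm$ is restricted from $H^{2c}(W)$. In particular, if a smooth hypersurface $X \subset \Proj^{2c+1}$ of even degree contains a linear subspace $\Lambda$ of dimension $c$, then $[\Lambda] \notin \ch^c(X)_\sm$.
\end{prop}
\begin{proof}
The pair $(W,X)$ is $2c$-connected by the Lefschetz hyperplane theorem. By the relative Hurewicz theorem, $\pi_{2c+1}(W,X)$ surjects onto $H_{2c+1}(W,X;\F)$. The kernel of $H_{2c}(X;\F) \to H_{2c}(W;\F)$ is thus spanned by maps from $S^{2c}$. By Example \ref{AlgebraicExample} and Corollary \ref{Spheres}, our cycle class vanishes on this kernel, so it is restricted from $W$.

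In the special case, a class restricted from $\Proj^{2c+1}$ has even intersection with the $c$-th power of the hyperplane class, whereas $\Lambda$ has degree one.
\end{proof}

\begin{prop}
We have $\ch^*(Q^n)_\sm = \ch^*(Q^n)$ if and only if $n \leq 4$.
\end{prop}
\begin{proof}
For $n \leq 4$ the ring $\ch^*(Q^n)$ is generated in codimension at most $2$. The case $n = 5$ is Corollary \ref{NotSurjective}, and even $n \geq 6$ is covered by Proposition \ref{Lefschetz}.

Suppose $n = 2c-1$ with $c \geq 4$, and let $\ell \in H^{2c}(Q^n)$ be the class of a maximal linear subspace. The circle bundle of $\mathcal{O}(-1)$ is the Stiefel manifold $V_2(\R^{2c+1})$. The group $H^{2c-2}(Q^n)$ is spanned by $h^{c-1}$, where $h$ is the hyperplane class, and $h^c = 0$ mod $2$. The Gysin sequence therefore shows that $\ell$ stays nonzero on the Stiefel manifold. It then stays nonzero on the $2c$-skeleton of its standard cell structure, which is
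$$S^{2c-1} \cup_2 e^{2c} \simeq S^{2c-2} \wedge \R\mathrm{P}^2.$$

Let $K$ be the product of $(S^1)^{2c-8}$ with a Klein bottle. The Klein bottle maps to $\R\mathrm{P}^2$ with odd degree, so there is a map
$$S^6 \times K \to S^{2c-2} \times \R\mathrm{P}^2 \to S^{2c-2} \wedge \R\mathrm{P}^2$$
that is injective on $H^{2c}$. The pullback of $\ell$ to $S^6 \times K$ is nonzero, and it does not come from $K$ because $\dim_\R K < 2c$. By Theorem \ref{Parity}, $\ell$ is not tautological.
\end{proof}

\begin{prop}
Let $\Fl(G)$ be the complete flag variety of a simple algebraic group $G$. Then $\ch^*(\Fl(G))_\sm = \ch^*(\Fl(G))$ if and only if $G$ is of type $A$ or $C$, where $B_2 = C_2$ and $D_3 = A_3$.
\end{prop}
\begin{proof}
In types $A$ and $C$ the flag variety is a tower of projective bundles, so its Chow ring is generated by divisors. Every other connected Dynkin diagram contains a subdiagram of type $G_2$, $B_3$ or $D_4$. Let $L$ be the corresponding Levi subgroup. The variety $\Fl(L)$ has a smooth morphism onto $Q^5$ in the first two cases, and onto $Q^6$ in the third. By Theorem \ref{Quadric}, the class of a point is not in $\ch^*(\Fl(L))_\sm$.

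Now $\Fl(L)$ is a fibre of the Zariski locally trivial projection from $\Fl(G)$ to a partial flag variety. The restriction $\ch^*(\Fl(G)) \to \ch^*(\Fl(L))$ is therefore surjective, and no lift of the class of a point lies in $\ch^*(\Fl(G))_\sm$.
\end{proof}

\begin{prop}
Every smooth projective variety of dimension $n \geq 7$ can be turned, by two blow-ups with smooth centres, into a variety $X$ with $\ch^*(X)_\sm \neq \ch^*(X)$.
\end{prop}
\begin{proof}
Blow up a point, and then blow up a copy of $Q^5$ inside the exceptional divisor $\Proj^{n-1}$. Let $i: E \to X$ be the second exceptional divisor. It is a $\Proj^{n-6}$-bundle $\rho: E \to Q^5$, with relative hyperplane class $\zeta = -i^*[E]$. The class $z = i_* \rho^* \ell_0$ satisfies
$$\rho_*(\zeta^{n-7} \cdot i^* z) = -\rho_*(\zeta^{n-6} \cdot \rho^* \ell_0) = -\ell_0.$$
By Corollary \ref{NotSurjective}, $z$ does not lie in $\ch^*(X)_\sm$.
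\end{proof}

Classes of codimension at most $2$ are always smooth pushforwards of Chern classes. Corollary \ref{NotSurjective} therefore leaves open only dimensions $3$ and $4$, where Kollár and Voisin have proposed very general hypersurfaces of degree $64$ in $\Proj^4$ as a candidate. Our method also detects only one factor of $2$, and it is tied to characteristic $0$.

\begin{que}
Is $\ch^*(X)_\sm = \ch^*(X)$ for all smooth complex projective varieties of dimension $3$ or $4$? In higher dimension, can the quotient contain an element of order $4$? Does Theorem \ref{Quadric} hold in positive characteristic?
\end{que}

\begin{thebibliography}{AMS}

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[An]{An} T. Annala, \emph{Bivariant derived algebraic cobordism}, J. Algebraic Geom. 30 (2021).

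\bibitem[BPX]{BPX} S. Bai, D. Pomerleano and G. Xu, \emph{Cohomological splitting over rationally connected bases}, arXiv:2406.00931.

\bibitem[BX]{BX} S. Bai and G. Xu, \emph{A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants}, arXiv:2201.02688.

\bibitem[Bo]{Bo} R. Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. 5 (1958).

\bibitem[FO]{FO} K. Fukaya and K. Ono, \emph{Floer homology and Gromov--Witten invariant over integer of general symplectic manifolds: summary}, Adv. Stud. Pure Math. 31 (2001).

\bibitem[Gi]{Gi} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no. 13.

\bibitem[Gr]{Gr} A. Grothendieck, \emph{Torsion homologique et sections rationnelles}, Séminaire Claude Chevalley 3 (1958), exposé 5.

\bibitem[HS]{HS} A. Hirschi and M. Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, arXiv:2212.11797.

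\bibitem[Hu]{Hu} C. Huang, \emph{Smoothing low-dimensional cycles in algebraic cobordism}, arXiv:2605.04347.

\bibitem[JK]{JK} T. Januszkiewicz and J. Kędra, \emph{Characteristic classes of smooth fibrations}, arXiv:math/0209288.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KM]{KM} J. Kędra and D. McDuff, \emph{Homotopy properties of Hamiltonian group actions}, Geom. Topol. 9 (2005).

\bibitem[KV]{KV} J. Kollár and C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. 200 (2024); arXiv:2311.04714.

\bibitem[LMP]{LMP} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).

\bibitem[LM]{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

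\bibitem[Re]{Re} A. Reznikov, \emph{Characteristic classes in symplectic topology}, Selecta Math. 3 (1997).

\bibitem[Sa]{Sa} Y. Savelyev, \emph{Quantum characteristic classes and the Hofer metric}, Geom. Topol. 12 (2008).

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[Yo]{Yo} S. Yokura, \emph{Oriented bivariant theories, I}, Internat. J. Math. 20 (2009).

\end{thebibliography}

\end{document}
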